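\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Nm}{Nm}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\ep{\varepsilon}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calz}{\mathcal{Z}}
\newcommand{\gs}[1]{\langle #1 \rangle}

\numberwithin{equation}{section}

\begin{document}

\title[Seshadri constants less than one]{Nef and big line bundles with Seshadri constants less than one at every point}
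\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a nef and big line bundle on a smooth complex projective variety
whose Seshadri constant is less than one at every point.
This disproves a conjecture of Ein, K\"uchle and Lazarsfeld.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a nef line bundle on a complex projective variety $Y$.
Following Demailly \cite{De1},
the Seshadri constant of $L$ at $y \in Y$ is
\[
\ep(L;y)=\inf_{C \ni y} \frac{L\cdot C}{\mult_y C},
\]
the infimum being taken over irreducible curves.
It is at least one if $L$ is ample and globally generated.
Without global generation,
examples of Miranda show that it can be arbitrarily small at special points
\cite[Proposition 1.5]{EKL}.

Ein, K\"uchle and Lazarsfeld \cite{EKL} conjectured that
$\ep(L;y) \geq 1$ at a very general point $y$ whenever $L$ is nef and big.
This is often called the Ein--Lazarsfeld conjecture;
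see \cite[Conjecture 5.2.4]{Laz} and \cite[Conjecture 7.15]{De2}.
Our main result is that it is false.

\begin{thm}\label{thm1}
Let $0<\delta \leq 1$.
There exist a smooth complex projective variety $Y$ and a semiample and big line bundle $L$ on $Y$
such that a general point $y \in Y$ lies on a subvariety $Z$ of positive dimension with
\[
L^{\dim Z}\cdot Z < \delta \cdot \mult_y Z .
\]
In particular, $\ep(L;y)<1$ for every $y \in Y$.
\end{thm}

For surfaces, the conjecture is a theorem of Ein and Lazarsfeld \cite{EL}.
In dimension $n$, the bound $\ep(L;y) \geq 1/n$ at very general points is proved in \cite{EKL}.
It was sharpened by Nakamaye \cite{Na},
and by Balla\"y \cite{Ba}, who obtained $(n+1)^{1/n-1}$.
Our varieties have very large dimension, and our line bundles are not ample.
We do not decide the conjecture in the special case of ample line bundles.

\vspace{2mm}
We deduce Theorem \ref{thm1} from an existence theorem for line bundles with prescribed intersection numbers.
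Its statement needs two terms.

\begin{defn}
A positive integer is \emph{$d$-rough} if all its prime factors are greater than $d$.
A sequence $b_0,\ldots,b_n$ of positive numbers is \emph{strictly log-concave}
if $b_j^2>b_{j-1}b_{j+1}$ for $0<j<n$.
\end{defn}

\begin{thm}\label{thm2}
Let $V$ be a smooth projective variety of dimension $n$ with a very ample line bundle $H$.
Assume that $H^{n-e}=G\Lambda$ in the Chow ring of $V$,
where $0 \leq e<n$, $\Lambda$ is an integral class, and $G$ is a $576n^4$-rough integer.
Let $b_0,\ldots,b_n$ be a strictly log-concave sequence of positive integers
such that $G$ divides $b_j$ for $j>e$.
Then there exist a smooth projective variety $Y$, a surjective morphism $g:Y \to V$,
and a semiample line bundle $L$ on $Y$ such that
\[
L^{\dim Y-j}\cdot (g^*H)^j = \frac{b_j}{G}\,(H^n) \qquad (0 \leq j \leq n).
\]
\end{thm}

Log-concavity is necessary by the Khovanskii--Teissier inequalities.
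Conversely, Shephard \cite{Sh} realized log-concave sequences by mixed volumes,
and Huh \cite{Hu} realized them by subvarieties of a product of two projective spaces, up to a common positive multiple.
The point of Theorem \ref{thm2} is that no multiple is needed,
and that one may even divide by $G$.
We apply it to a complete intersection $V$ of codimension $c$ and degree $G$.
The $c$ tangent hyperplanes at a point cut out a cycle of multiplicity at least $2^c$,
whereas $b_c$ can be chosen much smaller than $2^c$.

\vspace{2mm}
The difficulty in Theorem \ref{thm2} is to obtain a line bundle rather than a $\Q$-divisor.
A covering on which a $\Q$-divisor becomes integral multiplies all intersection numbers by its degree.
We show that the greatest common divisor of the possible degrees is controlled by the Chow ring,
and that it can be used in place of an actual degree by means of pencils with multiple fibers.
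Both steps rest on a comparison of lowest order terms with respect to a valuation.

\vspace{2mm}
Section 2 collects the known results that we use.
Coverings are treated in Section 3 and pencils in Section 4.
Theorem \ref{thm2} is proved in Section 5,
and Theorem \ref{thm1} is derived from it in Section 6.

\section{Preliminaries}

\subsection{Notations and conventions}

The ground field is $\C$, and varieties are irreducible and reduced.
We write $A_*(X)$ and $A^*(X)$ for Chow groups and rings.
Line bundles are written additively.
A line bundle, its first Chern class, and their pull-backs are often denoted by the same letter.
A line bundle is \emph{divisible by $m$} on $X$ if it lies in $m\Pic X$.

For a vector bundle $\mathcal{E}$ of rank $r$,
let $p:\P(\mathcal{E}) \to X$ be the bundle of one-dimensional quotients.
Its Segre classes are $s_j(\mathcal{E})=p_*(\calo(1)^{r-1+j})$.
The total Segre class is multiplicative in exact sequences,
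and equals $(1-x)^{-1}$ for a line bundle $x$.

\subsection{Seshadri constants}

Let $L$ be nef on a smooth projective variety $Y$.
Every subvariety $Z \ni y$ of positive dimension satisfies
\begin{equation}\label{eq_sesh}
L^{\dim Z}\cdot Z \geq \ep(L;y)^{\dim Z}\mult_y Z ,
\end{equation}
and $\ep(L;y)$ takes its largest value at very general points;
see \cite[Propositions 5.1.9 and 1.4.14]{Laz}.

\subsection{Coverings and affine bundles}\label{sub_cover}

Let $X$ be a smooth projective variety of dimension $d$, $\xi$ a line bundle, and $m \geq 1$.
Choose a line bundle $A$ and sections $s_0,\ldots,s_d$ of $\xi+mA$ without common zeros.
They define $X \to \P^d$.
Pulling back the $m$-th power map of $\P^d$,
we get a finite flat covering of $X$ of degree $m^d$ on which $\xi$ is divisible by $m$.
We call it the \emph{Bloch--Gieseker covering} defined by the $s_j$ (cf.\ \cite{BG}).

There is also a torsor $J \to X$ under a vector bundle of rank $d$ whose total space is affine \cite{Jo}.
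It is obtained by pulling back the complement of the incidence divisor in $\P^d \times (\P^d)^\vee$
by a finite morphism $X \to \P^d$.
For any torsor under a vector bundle, the pull-back on Chow groups is bijective.

\subsection{Chern classes}

Let $X$ be a smooth projective variety of dimension at most $d$.
For a subvariety $Z$ of codimension $k \geq 1$, we have $c_i(\calo_Z)=0$ for $0<i<k$ and
\begin{equation}\label{eq_chern}
c_k(\calo_Z)=(-1)^{k-1}(k-1)!\,[Z].
\end{equation}
If $K_0(X)$ is filtered by the codimension of supports, its $k$-th graded piece is a quotient of $A^k(X)$.
See \cite[Examples 15.1.5, 15.3.1 and 15.3.6]{Fu}.
Consequently the Chern character is an isomorphism
\begin{equation}\label{eq_ch}
\ch : K_0(X)[1/d!] \longrightarrow A^*(X)[1/d!].
\end{equation}

\subsection{Irreducible hypersurface sections}

We need the following quantitative form of Bertini's theorem.

\begin{thm}[Benoist \cite{Be}]\label{benoist}
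Let $X \subset \P^M$ be a variety of dimension $k \geq 2$, and let $\ell \geq 2$.
The hypersurfaces of degree $\ell$ whose intersection with $X$ is not irreducible of dimension $k-1$
lie in a closed set of codimension at least $\binom{\ell+k-1}{\ell}-k \geq \ell-1$.
\end{thm}

\subsection{Mixed volumes}

Let $\Delta \subset \R^n$ be the standard simplex.
For $a_1 \geq \cdots \geq a_n>0$, let $P$ be its image under the diagonal matrix with entries $a_1,\ldots,a_n$.
The mixed volume of $j$ copies of $P$ and $n-j$ copies of $\Delta$ is given by
\begin{equation}\label{eq_mv}
n!\,V(P[j],\Delta[n-j])=a_1\cdots a_j ;
\end{equation}
see \cite{Sh}, \cite{Hu}.
Mixed volumes, multiplied by $n!$,
are the intersection numbers of the corresponding nef $\R$-divisors on a toric variety.

\section{Roots of line bundles}

In Sections 3 and 4,
we fix a smooth projective variety $S$ of dimension $N \geq 1$,
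a line bundle $\xi$ on $S$, and an integer $m \geq 2$.

\begin{defn}
Let $U$ be a smooth quasi-projective variety with a morphism to $S$.
We write $\calz(U) \subset A_*(U)$ for the subgroup generated by the classes $g_*[Y]$,
where $g:Y \to U$ is a projective morphism from a variety on which $\xi$ is divisible by $m$.
\end{defn}

We may always assume that $Y$ is smooth and $\dim Y \leq \dim U$.
These subgroups are preserved by projective push-forward and smooth pull-back over $S$,
and by intersection with line bundles.
A Bloch--Gieseker covering shows that $m^N[S] \in \calz(S)$.
Our aim is to find smaller multiples of $[S]$ in $\calz(S)$.
The main step is the following lemma, which is in the spirit of Krasner's lemma.

\begin{lem}\label{key}
Let $Y$ be a smooth projective variety of dimension $d$, and assume that $m$ is $d$-rough.
Let $\Phi$ be an effective divisor on $Y$, and $D$ a line bundle which is trivial on $\Phi_{\mathrm{red}}$.
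Then $D \in A_{d-1}(Y)$ is an integral combination of push-forwards of projective varieties
on which $\calo(\Phi)$ is divisible by $m$.
\end{lem}

\begin{proof}
We may assume $\Phi \neq 0$.
Take a Bloch--Gieseker covering for $\calo(\Phi)$, and then extract an $m$-th root of the equation of $\Phi$.
This gives a finite flat morphism of schemes $\rho:Y_1 \to Y$, of degree $q$ say,
with $\rho^*\Phi=m\Phi_1$ for an effective Cartier divisor $\Phi_1$.
Let $\Psi$ be the subscheme $q\Phi$ and put $\Psi_1=\rho^{-1}(\Psi)$.
By the exponential map, the kernel of $\Pic \Psi \to \Pic \Psi_{\mathrm{red}}$ is a quotient of a $\C$-vector space.
Hence $D|_\Psi=qD_0$ for some $D_0 \in \Pic \Psi$.

In the Hilbert scheme of $Y_1$,
let $\mathcal{H}$ be the closure of the set of reduced subschemes of length $d+1$ contained in a fiber of $\rho$.
Since $\rho$ is finite, $\dim \mathcal{H} \leq d$.
Since $m>d$, the members of $\mathcal{H}$ supported on $\Phi_1$ are subschemes of $\Psi_1$.
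Let $A$ be sufficiently ample on $Y$, and let $F_1$ be a general section of $\rho^*(D_0+A)$ on $\Psi_1$.
Each subscheme of length $d+1$ imposes $d+1$ conditions on $F_1$. Therefore
\begin{equation}\label{eq_nonvan}
F_1|_\Gamma \neq 0 \quad \text{for every } \Gamma \in \mathcal{H} \text{ supported on } \Phi_1 .
\end{equation}
Also, $F_1$ is invertible at the generic points of $\Psi_1$.
Its norm $\Nm(F_1)$ is a section of $D+qA$ on $\Psi$, and extends to a section $F$ on $Y$.
The divisor of $F$ has no component in common with $\Phi$.
We have $qA=\rho_*(\rho^*A \cap [Y_1])$, and $\calo(\Phi)$ is divisible by $m$ on $Y_1$.
So it is enough to show that,
on a resolution of any component of $\{F=0\}$,
every coefficient of the pull-back of $\Phi$ is divisible by $m$.

Suppose that some coefficient $a>0$ is not.
A general arc transversal to the corresponding prime divisor gives $x:\Spec \C[[t]] \to Y$
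such that $F(x)=0$ and the equation of $\Phi$ has order $a$ along $x$.
Work over an affine neighborhood of $x(0)$ over which all our line bundles are trivial.
Let $y$ be an equation of $\Phi_1$, and lift $F_1$ to a function on $Y_1$.
Up to a unit, $F$ and $\Nm(F_1)$ agree on $\Psi$, so $\ord \Nm(F_1)(x) \geq qa$.
This norm is the product of the values of $F_1$ at the $q$ lifts of $x$ to $Y_1$ by Puiseux series, counted with multiplicities.
Thus some lift $x_0$ satisfies $\ord F_1(x_0) \geq a$.

The order of $y(x_0)$ is $a/m$, whose reduced denominator exceeds $d$.
Hence there are Galois conjugates $x_0,\ldots,x_d$ of $x_0$ over $\C((t))$
for which the leading coefficients of the $y(x_i)$ are distinct. They satisfy
\[
\ord F_1(x_i) \geq a, \qquad \ord \bigl(y(x_i)-y(x_j)\bigr)=a/m \quad (i \neq j).
\]
Let $O=\C[[t^{1/e}]]$ be a ring over which they are defined.
Let $R \subset O^{d+1}$ be the image of $\Gamma(\calo_{Y_1}) \otimes O$ under evaluation at $x_0,\ldots,x_d$.
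Then $R$ is free of rank $d+1$ over $O$ and defines an $O$-point of $\mathcal{H}$.
Its closed fiber $\Gamma=\Spec R/t^{1/e}R$ is supported on $\Phi_1$.
The elements $\prod_{j \neq i}(y-y(x_j))$ show that $R \supset t^{da/m}O^{d+1}$.
As $a>da/m$, the image of $F_1$ lies in $t^{1/e}R$.
This contradicts (\ref{eq_nonvan}).
\end{proof}

\begin{lem}\label{affine}
Let $U$ be a smooth quasi-projective variety over $S$,
and $\pi:J \to U$ a torsor under a vector bundle of rank $r$.
Assume that $m$ is $(\dim U+r(r+1)/2)$-rough.
If $z \in A_*(U)$ and $\pi^*z \in \calz(J)$, then $z \in \calz(U)$.
\end{lem}

\begin{proof}
We may pass to the flag bundle of the vector bundle,
because $z$ is recovered from its pull-back by intersecting with line bundles and pushing forward.
Then $J$ has dimension $\dim U+r(r+1)/2$ in terms of the original $U$,
and $\pi$ is a composition of torsors under line bundles.
So it suffices to treat the case where $r=1$ and $m$ is $(\dim J)$-rough.

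In this case $J$ is the complement of a section in the projectivization of a vector bundle of rank two.
Choose a smooth projective compactification $\bar U$ mapping to $S$
over which these data extend to a $\P^1$-bundle $\bar\pi:P \to \bar U$ with a section $\Sigma$.
Put $D=\calo(\Sigma)-\bar\pi^*N_{\Sigma/P}$. It is trivial on $\Sigma$.
Every $w \in A_*(P)$ can be written as $\bar\pi^*w_1+\Sigma\cdot\bar\pi^*w_2$, and then
\[
w|_J=\pi^*(w_1|_U), \qquad w_1=\bar\pi_*(D\cdot w).
\]
Let $Y \to J$ be a projective morphism with $Y$ smooth, $\dim Y \leq \dim J$, and $\xi$ divisible by $m$ on $Y$.
Extend it to $g:\bar Y \to P$ with $\bar Y$ smooth and projective, so that $g^{-1}(J)=Y$.
Since $\pi^*$ is bijective, we only have to show that $\bar\pi_*g_*(g^*D)|_U \in \calz(U)$.

On $\bar Y$ we can write $\xi=mT+\calo(\Phi+\Phi')$ with $T \in \Pic \bar Y$,
where $\Phi$ is an effective divisor lying over $\Sigma$ and $\Phi'$ lies over $\bar U \setminus U$.
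By Lemma \ref{key}, $g^*D$ is an integral combination of push-forwards of varieties on which $\calo(\Phi)$ is divisible by $m$.
On the parts of these varieties lying over $U$, the bundle $\xi$ is divisible by $m$.
\end{proof}

\begin{prop}\label{index}
Assume that $m$ is $(2N+2)^2$-rough.
Suppose that there are classes $z_i \in A^i(S)$ for $0 \leq i \leq N$ such that
\[
z_0=f[S], \qquad \xi z_i=mz_{i+1} \quad (0 \leq i<N).
\]
Then $f[S] \in \calz(S)$.
\end{prop}

\begin{proof}
Let $h$ be the hyperplane bundle of $\P^N$.
On $S \times \P^N$, put $M=\xi-mh$ and $z=\sum_i z_ih^{N-i}$.
The assumption gives $M\cdot z=0$.
Let $X=\P(\calo \oplus M)$, which has dimension $d=2N+1$,
and let $\Sigma=\Sigma_0 \sqcup \Sigma_\infty$ be the union of its two standard sections.
On $X \setminus \Sigma$, the bundle $M$ is trivial, so $\xi$ is divisible by $m$.
The class $w=\Sigma_0\cdot z \in A^{N+1}(X)$ restricts to zero on $\Sigma$,
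and its push-forward to $S$ is $f[S]$.

Apply (\ref{eq_ch}) to $X$, $\Sigma_0$ and $\Sigma_\infty$.
We find $\kappa \in K_0(X)$ with $\kappa|_\Sigma=0$ and $\ch \kappa=uw$, where $u$ is a power of $d!$.
Then
\begin{equation}\label{eq_kappa}
c_{N+1}(\kappa)=(-1)^NN!\,uw \quad \text{in } A^*(X)[1/d!].
\end{equation}
Let $\pi:J \to X$ be as in Section \ref{sub_cover}, and put $J_\Sigma=\pi^{-1}(\Sigma)$.
Since $J$ is affine, $\pi^*\kappa=[\mathcal{P}]-[\calo^{\oplus r}]$ for a vector bundle $\mathcal{P}$ of rank $r>N$.
Its restriction to $J_\Sigma$ is stably trivial.
After adding trivial summands, we may assume that it is trivial.

Take $r-N$ sections of $\mathcal{P}$ which are general among those extending a fixed part of a frame on $J_\Sigma$.
The sections vanishing on $J_\Sigma$ generate $\mathcal{P}$ on $J \setminus J_\Sigma$.
Hence the locus where our sections are dependent is empty or of pure codimension $N+1$,
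and it carries a cycle representing $c_{N+1}(\mathcal{P})$ \cite[Example 14.4.1]{Fu}.
This locus is closed in $J$ and disjoint from $J_\Sigma$. Thus $c_{N+1}(\mathcal{P}) \in \calz(J)$.

Since $d+d(d+1)/2 \leq (2N+2)^2$, Lemma \ref{affine} gives $c_{N+1}(\kappa) \in \calz(X)$.
By (\ref{eq_kappa}), $u'f[S] \in \calz(S)$ for an integer $u'$ prime to $m$.
As $m^N[S] \in \calz(S)$, the proposition follows.
\end{proof}

\section{Multiple fibers}

Proposition \ref{index} expresses $f$ as an integral combination of degrees of coverings, possibly with negative coefficients.
In this section we turn it into an intersection number of nef line bundles.

The next lemma lets us cut by an ample line bundle which may have no sections.
It uses the forms $\sum t^iX_i^q$,
the classical examples of forms without nontrivial zeros over a discretely valued field (cf.\ \cite{Lan}).
We write $\eta$ for the hyperplane bundle of $\P^1$.

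\begin{lem}\label{pencil}
Let $X \to T$ be a morphism of projective varieties with $\dim X \geq 2$,
all of whose fibers are irreducible of dimension $k \geq 1$.
Let $\gamma$ be an ample line bundle on $X$.
Then there exist positive integers $u,u'$ and a subvariety $X' \subset X \times \P^1$ mapping onto $X$ such that
\begin{itemize}
\item[i)] the class of $X'$ is $u\gamma+u'\eta$,
\item[ii)] $\eta$ is divisible by $u$ on every smooth projective variety mapping onto $X'$,
\item[iii)] if $k \geq 2$, all fibers of $X' \to T \times \P^1$ are irreducible of dimension $k-1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $d=\dim X$.
Take distinct primes $\ell_0,\ell_1>d+2$ so large that the $\ell_i\gamma$ are very ample and normally generated.
Put $u_i=\ell_i^2$ and $u=u_0u_1$.
Choose general sections $a_0,\ldots,a_d$ of $u_1\gamma$, general sections $b_0,\ldots,b_d$ of $u_0\gamma$,
and then a general section $c$ of $u\gamma$.
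With $t$ the coordinate of $\P^1$, let $X'$ be the zero set of the section
\[
F=\sum_{i=0}^d t^ia_i^{u_0}+t^{d+1}c+\sum_{i=0}^d t^{2d+2-i}b_i^{u_1}
\]
of $u\gamma+(2d+2)\eta$.
It maps onto $X$ and has no component over $t=0,\infty$.
Over $t \neq 0,\infty$, the zero scheme is irreducible and reduced by Bertini's theorem. This gives i).

For $t=0$ and $t=\infty$ the equation is $a_0=0$ and $b_0=0$ respectively.
For any other value of $t$, it runs through all sections of $u\gamma$ as $c$ varies.
Since $\ell_i-1>\dim T+1$, Theorem \ref{benoist} and a dimension count give iii).

To prove ii), let $v$ be the order along a prime divisor on a smooth projective variety mapping onto $X'$,
and assume $\tau=v(t)>0$.
The $a_i$ have no common zero.
So the least of the numbers $i\tau+u_0v(a_i)$ is at most $d\tau$,
while the remaining terms of $F$ have order at least $(d+1)\tau$.
Since $F=0$, the least value is attained at two indices $i \neq j$.
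Then $u_0$ divides $(i-j)\tau$, hence $\tau$.
Thus the fiber over $0$ is divisible by $u_0$ as a divisor.
In the same way the fiber over $\infty$ is divisible by $u_1$.
Since $u_0$ and $u_1$ are coprime, ii) follows.
\end{proof}

\begin{lem}\label{family}
Assume that $m$ is $2N$-rough and $f[S] \in \calz(S)$ with $f>0$.
Then there exist a projective variety $X \to S$ and $k \geq 2$ such that
\begin{itemize}
\item[i)] $\xi$ is divisible by $m$ on $X$,
\item[ii)] all fibers of $X \to S$ are irreducible of dimension $k$,
\item[iii)] there are ample line bundles $\gamma_1,\ldots,\gamma_{k-1}$ and a line bundle $\gamma_k$ on $X$
whose product has degree $f$ on a general fiber.
\end{itemize}
\end{lem}

\begin{proof}
There are finitely many smooth projective varieties $E_\lambda$, generically finite and surjective over $S$,
such that $f$ is an integral combination of their degrees and $\xi=mT$ on $E=\bigsqcup E_\lambda$ for some $T \in \Pic E$.
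Put $r=2N+1$ and embed $E$ in $\P^r$, hence in $P=S \times \P^r$. Let $d=\dim P$.
We first construct a Bloch--Gieseker covering of $P$ which contains $E$.

For $0 \leq i \leq N$ and $0 \leq j \leq d$,
choose distinct points $p_{ij} \in \P^r \setminus E$ and a nonzero tangent vector at each of them.
Let $A$ be sufficiently ample on $P$, and let $a_0,\ldots,a_d$ be general sections of $T+A$ on $E$.
Let $s_0,\ldots,s_d$ be sections of $\xi+mA$ on $P$ which are general subject to
\[
s_j|_E=a_j^m, \qquad s_j|_{S \times p_{ij}}=0 \quad (0 \leq i \leq N).
\]
A dimension count on $E$, on each $S \times p_{ij}$, and on the rest of $P$ shows that they have no common zero.
Let $X \to P$ be the covering they define. The $a_j$ lift $E$ to a closed subscheme of $X$.

At a point of $E$, at most $N$ of the $a_j$ vanish.
The differentials of the corresponding $s_j$ are conormal vectors of $E$, which can be varied freely.
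Their linear dependence is a condition of codimension at least $r-N+1>N$,
so they are independent at every point of $E$.
Therefore $X$ is smooth along $E$.

Fix $j$. Call $i$ \emph{good} for $v \in S$ if, at $(v,p_{ij})$,
the derivative of $s_j$ along the chosen tangent vector and all the $s_{j'}$ with $j' \neq j$ are nonzero.
The points $v$ for which $i$ is not good form a union of general very ample divisors,
and these divisors are chosen independently for different $i$.
Since $i$ takes $N+1$ values, every $v$ has a good index.
Thus on each $v \times \P^r$, the divisor of each $s_j$ has a simple component contained in none of the others.
By Kummer theory and flatness, all fibers of $X \to S$ are integral. Hence so is $X$.

As $X$ is smooth along $E$, each $\calo_{E_\lambda}$ has a finite resolution by vector bundles on $X$.
On a general fiber $X_v$, it restricts to a resolution of the structure sheaf of $\deg (E_\lambda/S)$ smooth points.
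By (\ref{eq_chern}) on a desingularization of $X_v$,
the class $c_r(\calo_{E_\lambda})$ has degree $(2N)!\deg(E_\lambda/S)$ on $X_v$.
The $r$-th power of the hyperplane class of $\P^r$ has degree $m^d$, which is prime to $(2N)!$.
So $f$ is the degree on $X_v$ of an integral polynomial in Chern classes of vector bundles on $X$.

Replace $X$ by the fiber product of the flag bundles of these vector bundles, multiplied by $\P^1$.
Then i) and ii) hold for some $k \geq 2$.
Let $I$ be the $k$-linear intersection form on a general fiber,
defined on the lattice $N^1(X)$ of numerical classes of line bundles.
By the splitting principle, the greatest common divisor $f'$ of the values of $I$ divides $f$.

We choose $\gamma_1,\ldots,\gamma_{k-1}$ successively so that
the values of $I(\gamma_1,\ldots,\gamma_i,-)/f'$ remain coprime.
Given $\gamma_1,\ldots,\gamma_{i-1}$ with $i<k$, consider the homomorphism
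\[
\iota : \gamma \longmapsto I(\gamma_1,\ldots,\gamma_{i-1},\gamma,-)/f'
\]
from $N^1(X)$ to the lattice of $(k-i)$-linear forms.
It is nonzero modulo every prime.
By the Smith normal form, $\iota(\gamma)$ is primitive for some $\gamma$.
Moreover $\iota$ has rank at least two.
Indeed, let $\eta$ come from the factor $\P^1$ and let $A'$ be ample.
Then $\iota(\eta) \neq 0$ vanishes on $(\eta,A',\ldots,A')$, and $\iota(A')$ does not.
Hence there is an ample $A'$ such that the pair $\iota(\gamma),\iota(A')$ has a $2\times 2$ minor $\pm D$ with $D>0$.
Put $\gamma_i=\gamma+lDA'$ with $l \gg 0$.
It is ample, and $\iota(\gamma_i)$ is nonzero modulo every prime, whether or not the prime divides $D$.
At the end, the linear form $I(\gamma_1,\ldots,\gamma_{k-1},-)$ takes the value $f'$, hence also $f$.
\end{proof}

\begin{prop}\label{realize}
Assume that $\xi$ is semiample, $m$ is $2N$-rough, and $f[S] \in \calz(S)$ with $f>0$.
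Then there exist a smooth projective variety $Y$ mapping onto $S$ and a semiample line bundle $L$ on $Y$ such that
\[
L^{\dim Y-j}\cdot H^j=f\cdot\bigl((\xi/m)^{N-j}\cdot H^j\bigr) \qquad (0 \leq j \leq N)
\]
for every line bundle $H$ on $S$.
\end{prop}

\begin{proof}
Take $X_0=X$ and $\gamma_1,\ldots,\gamma_k$ as in Lemma \ref{family}.
We apply Lemma \ref{pencil} $k$ times to obtain $X_i \subset X_{i-1} \times \P^1$, lying over $S \times (\P^1)^i$.
Let $\eta_i$ come from the $i$-th factor $\P^1$, and let $u^{(i)}$ be the integer $u$ of the $i$-th step.
For $i<k$, we use the ample bundle $\gamma_i+\eta_1+\cdots+\eta_{i-1}$.

The fibers of $X_{k-1} \to S \times (\P^1)^{k-1}$ are irreducible curves, and $\gamma_k$ has positive degree on a general one.
Every fiber is the support of a limit of general fibers, so $\gamma_k$ is relatively ample.
In the last step, we use the sum of $\gamma_k$ and a sufficiently ample bundle from the base.

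Let $W$ be a resolution of $X_k$, so $\dim W=N+k$.
On $W$ we can write $\xi=m\beta$ and $\eta_i=u^{(i)}\phi_i$ with semiample line bundles $\beta$ and $\phi_i$.
Since $\eta_i^2=0$, Lemma \ref{pencil} i) shows that $\eta_1\cdots\eta_k$ has degree $f\prod_i u^{(i)}$ on a general fiber of $W \to S$.
Hence $\phi_1\cdots\phi_k$ pushes forward to $f[S]$.

Put $Y=\P(\beta \oplus \phi_1 \oplus \cdots \oplus \phi_k)$ and $L=\calo_Y(1)$, which is semiample.
The push-forward of $L^{\dim Y-j}$ to $W$ is the sum of all monomials of degree $N+k-j$ in $\beta,\phi_1,\ldots,\phi_k$.
Numerically, $\phi_i^2=0$, and $\beta^aH^j=0$ for $a+j>N$.
Thus only $\beta^{N-j}\phi_1\cdots\phi_k$ contributes to the product with $H^j$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

It remains to find data $(S,\xi,m,f)$ which satisfy the hypotheses of Proposition \ref{index}
and have the right intersection numbers.
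We solve the numerical problem once over $\R$ with positivity,
and once over $\Z[1/G]$ without positivity.
Weak approximation then combines the two solutions.

\begin{proof}[Proof of Theorem \ref{thm2}]
Put $\sigma_i=b_{n-i}/G$.
We identify the sequence $\sigma$ with the element $\sum_i \sigma_ih^i$ of $A^*(\P^n)_\Q=\Q[h]/(h^{n+1})$.

\vspace{2mm}
\noindent\emph{Step 1. A variety $B$ over $\P^n$.}
Let $\mathbb{B} \subset \R^{n+1}$ be a closed ball with center $\sigma$ and radius $\delta_0>0$,
consisting of positive log-concave sequences.
For $s \in \mathbb{B}$, let $P(s)$ be the simplex in (\ref{eq_mv}) with $a_i=s_i/s_{i-1}$.
Using a partition of unity $(\chi_l)$, we can approximate $P(s)$ uniformly by Minkowski sums $\sum_l \chi_l(s)P(s^{(l)})$,
where the $s^{(l)}$ are finitely many rational points of $\mathbb{B}$.
Let $B_0$ be a smooth projective toric variety whose fan refines the normal fans of $\Delta$ and of all $P(s^{(l)})$.
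Let $\tau:B_0 \to \P^n$ be the birational morphism given by $\Delta$, and put $h_0=\tau^*\calo(1)$.
The Minkowski sums define nef $\R$-divisor classes $\alpha(s)$ on $B_0$, continuous in $s$.
If the approximation is fine enough, (\ref{eq_mv}) and the continuity of mixed volumes give
\begin{equation}\label{eq_approx}
\bigl\| \bigl(s_0\,\alpha(s)^jh_0^{n-j}\bigr)_{0 \leq j \leq n}-s \bigr\| \leq \delta_0/2 \qquad (s \in \mathbb{B}).
\end{equation}

Let $\P^k$, $k=n^2+2n$, be the projective space of square matrices of size $n+1$, with hyperplane class $\zeta$.
Regarding points of $\P^n$ as lines in $\C^{n+1}$, put
\[
B_1=\{(v,b,\varphi) \in \P^n \times B_0 \times \P^k \mid \varphi(v) \subset \tau(b)\}.
\]
This is a projective bundle over $\P^n \times B_0$, and $\dim B_1=n+k$.
Let $h$ come from the first factor.
The fiber of $B_1$ over an invertible $\varphi$ is the graph of $\varphi^{-1}\circ\tau$. Hence
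\begin{equation}\label{eq_graph}
\zeta^k\alpha^jh^{n-j}=\alpha^jh_0^{n-j}
\end{equation}
for every divisor class $\alpha$ on $B_0$, where the two sides are computed on $B_1$ and $B_0$.
Finally, put
\[
B=B_1 \times \P^1 \times \prod_{i=1}^n \P^i .
\]
Let $\omega,\omega_1,\ldots,\omega_n$ be the hyperplane classes of the new factors, and set $\omega_0=0$.
The first projection $\pi:B \to \P^n$ is smooth with connected fibers.
Let $r=\dim B$ and $d=r-n$. Whatever $B_0$ is, we have
\begin{equation}\label{eq_dim}
r=n^2+3n+1+n(n+1)/2 \leq 6n^2 .
\end{equation}
The ring $A=A^*(B)$ is generated by divisor classes.
It is free over $\Z[h]/(h^{n+1})$ with a homogeneous basis $e_0,\ldots,e_w$
such that $\deg e_l<d$ for $l<w$, $\deg e_w=d$, and $\pi_*e_w=1$.

\vspace{2mm}
\noindent\emph{Step 2. A family of Segre classes.}
For a divisor class $x$, write $\gs{x}=(1-x)^{-1}$.
Taking logarithms, we see that
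\[
Q(a;x_1,\ldots,x_j):=\prod_{I \subset \{1,\ldots,j\}}\Bigl\langle a+\sum_{i \in I}x_i\Bigr\rangle^{(-1)^{j-|I|}}
=1+(j-1)!\,x_1\cdots x_j+\cdots,
\]
where the omitted terms have degree greater than $j$. If $x_1=0$, then $Q=1$.
Choose monomials $x_{l,1}\cdots x_{l,j_l}$ in integral divisor classes which form a basis of $A_\Q^{>0}$.
For divisor classes $a,\mu_i,\nu_i$ and scalars $\epsilon, t_l$, define
\begin{equation}\label{eq_theta}
\Theta=\gs{2a}^{\rho+r}\prod_{i=1}^{2n+2}\frac{\gs{a+\mu_i}}{\gs{a+\nu_i}}
\prod_l Q(a;t_lx_{l,1},\epsilon x_{l,2},\ldots,\epsilon x_{l,j_l}).
\end{equation}
Here $\rho$ is the number of factors $\gs{x}^{-1}$ in the two products, including those inside the $Q$'s.
We never cancel factors.

The degree $j$ part of $\Theta$ involves only the $t_l$ with $j_l \leq j$.
Those with $j_l=j$ occur only in the terms $(j-1)!\,\epsilon^{j-1}t_l\,x_{l,1}\cdots x_{l,j}$.
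So for given $a,\mu,\nu$ and $\epsilon \neq 0$, every element of $1+A^{>0}_\Q$ equals $\Theta$ for a unique $t=(t_l)$.
The same holds over any field of characteristic zero, and
\begin{equation}\label{eq_solve}
t \text{ is a polynomial over } \Q \text{ in } a,\ \mu,\ \nu,\ \epsilon^{\pm 1} \text{ and } \Theta .
\end{equation}

We call real parameters $(a,\mu,\nu,\epsilon,t)$ \emph{positive}
if $x$ is ample for every factor $\gs{x}$ of (\ref{eq_theta}),
and $2a-x$ is ample for every factor $\gs{x}^{-1}$.
This is an open condition.

\vspace{2mm}
\noindent\emph{Step 3. Two solutions.}
First take $t=0$, $\nu=0$, and
\[
\mu=(\alpha(s),K\zeta,\omega,\omega_1,\ldots,\omega_n,0,\ldots,0),
\]
where $s \in \mathbb{B}$ and $K>0$. Put $\psi(s)=s_0K^{-k}\pi_*\Theta \in \R^{n+1}$.
If $a=0$, then (\ref{eq_graph}) shows that the $j$-th coordinate of $\psi(s)$ is $s_0\,\alpha(s)^jh_0^{n-j}+O(1/K)$, uniformly in $s$.
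Fix a large $K$ and then a small ample $a$.
By (\ref{eq_approx}), we get $\|\psi(s)-s\| \leq \delta_0$ on $\mathbb{B}$.
Brouwer's fixed point theorem for $s \mapsto \sigma+s-\psi(s)$ gives $s$ with $\psi(s)=\sigma$.
For small $\epsilon \neq 0$ the parameters are positive.
Thus a positive multiple $\theta_\infty$ of the resulting $\Theta$ satisfies $\pi_*\theta_\infty=\sigma$.

Next take $t=0$, $a=0$ and $\epsilon=1$.
For $c_0,\ldots,c_n \in \frac1G\Z$, we can choose $\mu,\nu$ with coefficients in $\frac1G\Z$ so that $\Theta$ equals
\[
\theta'=\gs{\zeta}\prod_{i=1}^n\gs{\omega_i}\prod_{i=0}^n\frac{\gs{\omega_i-h+c_i\omega}}{\gs{\omega_i-h}} .
\]
Since $\omega^2=0$, the last product is $1+\omega\sum_i c_i\gs{\omega_i-h}$.
By (\ref{eq_graph}), the push-forward of $\gs{\zeta}$ from $B_1$ to $\P^n$ is $1$. Therefore
\[
\pi_*\theta'=\sum_{i=0}^n c_i\sum_{j=0}^i(1+h)^{-j-1}.
\]
The $n+1$ inner sums form a $\Z$-basis of $\Z[h]/(h^{n+1})$.
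So we can choose the $c_i$ with $\pi_*\theta'=\sigma$.

\vspace{2mm}
\noindent\emph{Step 4. A globally generated vector bundle.}
The tuples $(a,\mu,\nu,\epsilon,\theta)$ with $\theta \in A_\Q$ and $\pi_*\theta=\sigma$ form an affine space over $\Q$.
By weak approximation, it has a rational point which is close to the first solution in the real topology,
and close to the second solution in the $\ell$-adic topology for every prime $\ell \leq 576n^4$.
Let $c>0$ be the constant term of this $\theta$, and determine $t$ by $\Theta=\theta/c$.
By (\ref{eq_solve}), $t$ is close to $0$ in all these topologies.
Hence the parameters are positive.
Since $G$ is $576n^4$-rough, the parameters and $\theta$ have a $576n^4$-rough common denominator $M \geq 2$.
Enlarging $M$, we may assume that the ample classes in the definition of positivity become very ample when multiplied by $M$.

Consider a general homomorphism $\bigoplus \calo(Mx) \to \calo(2Ma)^{\oplus(\rho+r)}$,
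where the sum runs over the $\rho$ factors $\gs{x}^{-1}$.
It drops rank in codimension $r+1$, that is, nowhere.
So its cokernel is a globally generated bundle of rank $r$.
Add a summand $\calo(Mx)$ for each factor $\gs{x}$ in the two products of (\ref{eq_theta}),
and divide by general sections until the rank is $r$ again.
We obtain a globally generated vector bundle $\mathcal{E}$ of rank $r$ on $B$ with
\begin{equation}\label{eq_segre}
s_j(\mathcal{E})=M^j\theta_j/c ,
\end{equation}
where $\theta_j$ is the degree $j$ part of $\theta$.

\vspace{2mm}
\noindent\emph{Step 5. Divisibility.}
Choose a finite morphism $V \to \P^n$ which pulls $h$ back to $MH$.
Let $p:\P(\mathcal{E}) \to B$ be the projection, and put
\[
S=V \times_{\P^n}\P(\mathcal{E}), \qquad \xi=\calo_{\P(\mathcal{E})}(1), \qquad m=M^2, \qquad f=cM^dm^{r-1}.
\]
Then $S$ is a smooth projective variety of dimension $N=2r-1$, and $\xi$ is globally generated.
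By (\ref{eq_dim}), $m$ is $(2N+2)^2$-rough.

Let $R \subset \Q[H]/(H^{n+1})$ be the subgroup generated by $H^i$ for $i<n-e$ and $H^i/G$ for $i \geq n-e$.
We let $h$ act on it as $MH$.
Sending $H^{n-e+i}/G$ to $\Lambda H^i$ defines a $\Z[H]$-linear map $R \to A^*(V)$.
It induces an $A^*(\P(\mathcal{E}))$-linear map from the free abelian group
\[
\mathcal{R}=R \otimes_{\Z[h]} A^*(\P(\mathcal{E}))=\bigoplus_{l}\bigoplus_{0 \leq u<r} R\,e_l\,\xi^u
\]
to $A^*(S)$.
We claim that $z_i=f\xi^i/m^i \in \mathcal{R}_\Q$ lies in $\mathcal{R}$ for $0 \leq i \leq N$.

An element $z \in \mathcal{R}_\Q$ lies in $\mathcal{R}$ if and only if
$p_*(\xi^uz) \in \bigoplus_l Re_l$ for $0 \leq u<r$,
because these push-forwards are related to the coefficients of $z$ by a unitriangular matrix over $A$.
By (\ref{eq_segre}),
\[
p_*(\xi^uz_i)=m^uM^{d-j}\theta_j, \qquad j=i+u-r+1 ,
\]
with $\theta_j=0$ for $j<0$.
Write $\theta=\sum_{l,q}\theta_{l,q}\,h^qe_l$. Then
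\begin{equation}\label{eq_scale}
M^{d-j}\theta_j=\sum_{q+\deg e_l=j}M^{d-\deg e_l}\,\theta_{l,q}\,H^qe_l .
\end{equation}
For $l<w$, the coefficient is an integer since $M\theta$ is integral.
For $l=w$, the term is $\sigma_qH^qe_w$ since $\pi_*\theta=\sigma$,
and $\sigma_qH^q \in R$ by the assumption on the $b_j$.
This proves the claim. In particular $f=z_0$ is a positive integer.

The relations $\xi z_i=mz_{i+1}$ hold in $\mathcal{R}$, hence in $A^*(S)$.
By Proposition \ref{index}, $f[S] \in \calz(S)$.
Take $Y$ and $L$ as in Proposition \ref{realize}.
For $0 \leq j \leq n$, we have $p_*z_{N-j}=M^{j-n}\theta_{d+n-j}$.
In its expansion (\ref{eq_scale}), only the term with $l=w$ survives multiplication by $H^j$. Thus
\[
L^{\dim Y-j}\cdot H^j=z_{N-j}\cdot H^j=\sigma_{n-j}(H^n)=\frac{b_j}{G}(H^n). \qedhere
\]
\end{proof}

\section{Complete intersections and Seshadri constants}

We now choose $V$ and the sequence $(b_j)$.
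Fix $c \geq 1$. For a prime $p$, put $G=p^c$,
let $e$ be the least integer with $(4/3)^e \geq G$, and put $n=2e+c$.
Then $e>c$.
Since $n=O(\log p)$, we can and do choose $p$ so large that $p>576n^4$.

\begin{lem}\label{ci}
There is a smooth complete intersection $V \subset \P^{n+c}$ of $c$ hypersurfaces of degree $p$
whose hyperplane class $H$ satisfies $H^{n-e}=G\Lambda$ for some $\Lambda \in A_e(V)$.
Every linear subspace of codimension at most $c$ meets $V$ properly.
\end{lem}

\begin{proof}
Use coordinates $x_0,\ldots,x_e,z_1,\ldots,z_c,w_1,\ldots,w_{n-e}$, and define $V$ by
\[
z_i^p+\sum_{j=1}^{n-e}w_jF_{ij}=0 \qquad (1 \leq i \leq c)
\]
with general forms $F_{ij}$ of degree $p-1$.
The section of $V$ by $\{w=0\}$ is the linear space $\Lambda=\{z=w=0\} \cong \P^e$ with multiplicity $p^c$.
Away from $\Lambda$, $V$ is smooth of dimension $n$ by Bertini's theorem.
Along $\Lambda$, the nonzero part of the Jacobian matrix is the $c \times (e+c)$ matrix $(F_{ij})$.
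It drops rank in codimension $e+1$, hence nowhere on $\Lambda$.
This proves the first assertion.

Suppose that a linear subspace $\Pi$ of codimension $j<c$ meets $V$ properly.
Since $2j<n$, the Lefschetz theorem shows that each component of $V \cap \Pi$ has degree divisible by $G=\deg V$.
So the complete intersection $V \cap \Pi$ is integral.
Its ideal in $\Pi$ is generated in degree $p$, so it lies in no hyperplane of $\Pi$.
The second assertion follows by induction on $j$.
\end{proof}

\begin{lem}\label{sequence}
There is a strictly log-concave sequence of positive integers $b_0,\ldots,b_n$
such that $b_j \leq 60\,(3/2)^j$ for all $j$, and $G$ divides $b_j$ for $j>e$.
\end{lem}

\begin{proof}
Put $g_j=1$ for $j<e$ and $g_j=G$ for $j \geq e$.
Let $b_0=60$ and $b_1=90$.
For $j \geq 1$, let $b_{j+1}$ be the largest multiple of $g_j$ which is less than $b_j^2/b_{j-1}$.
The ratios $r_j=b_{j+1}/b_j$ satisfy $r_0=3/2$ and
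\[
r_{j-1}-g_j/b_j \leq r_j<r_{j-1}.
\]
If $r_0,\ldots,r_{j-1} \geq 4/3$, then $b_i \geq 60\,(4/3)^i$ for $i \leq j$, and so
\[
\frac32-r_j \leq \sum_{i=1}^j\frac{g_i}{b_i}
\leq \frac1{60}\Bigl(\sum_{i \geq 1}(3/4)^i+G\sum_{i \geq e}(3/4)^i\Bigr) \leq \frac7{60}<\frac16 .
\]
By induction, all the ratios lie in $[4/3,3/2]$, and the lemma follows.
\end{proof}

To finish, we cut by tangent hyperplanes.
This is a standard way to produce subvarieties of high multiplicity on complete intersections (cf.\ \cite{IM}).

\begin{cor}[=Theorem \ref{thm1}]
Let $0<\delta \leq 1$.
There exist a smooth projective variety $Y$ and a semiample and big line bundle $L$ on $Y$
such that a general point $y$ lies on a subvariety $Z$ of positive dimension with $L^{\dim Z}\cdot Z<\delta\mult_yZ$.
In particular, $\ep(L;y)<1$ for every $y \in Y$.
\end{cor}

\begin{proof}
Choose $c$ with $60\,(3/4)^c<\delta$.
Apply Theorem \ref{thm2} to the data of Lemmas \ref{ci} and \ref{sequence}.
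Since $(H^n)=G$, we obtain $g:Y \to V$ and a semiample $L$ with
\[
L^{\dim Y-j}\cdot (g^*H)^j=b_j \qquad (0 \leq j \leq n).
\]
As $b_0>0$, $L$ is big.

Let $y$ be a point at which $g$ is smooth.
The projective tangent space of $V$ at $g(y)$ is an intersection of $c$ hyperplanes.
Their pull-backs $D_1,\ldots,D_c \in |g^*H|$ have multiplicity at least two at $y$,
and they meet properly near $y$ by Lemma \ref{ci}.
Put $Z_0=Y$, and let $Z_i$ be the part of the cycle $D_i\cdot Z_{i-1}$ formed by the components through $y$.
Then $\mult_yZ_c \geq 2^c$ by \cite[Corollary 12.4]{Fu}.
The discarded components are effective, and $L$ and $g^*H$ are nef. Hence
\[
L^{\dim Y-c}\cdot Z_c \leq b_c \leq 60\,(3/2)^c<\delta\,2^c \leq \delta\mult_yZ_c .
\]
Some component $Z$ of $Z_c$ therefore has the required property.
By (\ref{eq_sesh}), $\ep(L;y)<1$ on a dense open subset of $Y$.
Since the Seshadri constant is largest at very general points, it is less than one everywhere.
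\end{proof}

\begin{rem}
(1) The value $c=15$ is enough for a counterexample.
The bundle $L$ is not ample,
since it restricts to $\phi_1$ on a section of the projective bundle in Proposition \ref{realize}.\\
(2) The proof gives $\ep(L;y)<\delta^{1/(\dim Y-c)}$, and $\dim Y$ grows as $\delta$ decreases.
So it does not exclude a positive lower bound at very general points which is independent of the dimension.
\end{rem}

\end{document}
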